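# The Banach space $c_0$ has infinite injective dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that $\operatorname{Ext}^n(c_0(\mathfrak c),c_0)\neq0$ for every $n\ge1$. Hence $c_0$ has infinite injective dimension. The best previous lower bounds were $2$ in ZFC and $3$ under CH. It follows that the condensed abelian group $\mathbb Z[\beta\mathbb N\times\beta\mathbb N]$ has infinite projective dimension, which answers a question of Clausen and Scholze. We also extend to all degrees the theorems of Castillo and of Avilés, Marciszewski and Plebanek on twisted sums of $c_0$ and $C(K)$. Under Martin's axiom the density $\mathfrak c$ is optimal in all degrees $n\ge 2$.

## 1. Introduction

Banach spaces are real and compact spaces are Hausdorff. We write $\mathfrak c=2^{\aleph_0}$ and $\omega^*=\beta\omega\setminus\omega$. The one-point compactification of a discrete set of size $\kappa$ is denoted by $A(\kappa)$. A compact space has *finite height* if one of its finite Cantor–Bendixson derivatives is empty.

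The *injective dimension* $\operatorname{id}(Y)$ of a Banach space $Y$ is the least $n$ for which there is an exact sequence $0\to Y\to I_0\to\dots\to I_n\to0$ with all $I_j$ injective. Equivalently, it is the least $n$ such that $\operatorname{Ext}^{n+1}(X,Y)=0$ for all $X$. It is infinite if there is no such $n$. This invariant was considered by Wodzicki [17] and studied by Cabello Sánchez, Castillo and García [6].

### Previous results

Cabello Sánchez, Castillo, Kalton and Yost [7] asked whether $\operatorname{Ext}^1(C(K),c_0)\ne0$ for every nonmetrizable compact $K$. Castillo [8] proved this under CH for $K$ of finite height. Avilés, Marciszewski and Plebanek [4] proved it under CH for all nonmetrizable $K$, and in ZFC for $K$ of finite height and weight at least $\operatorname{cf}\mathfrak c$. Marciszewski and Plebanek [14] gave counterexamples under $\mathrm{MA}(\aleph_1)$.

Much less was known in higher degrees. The theorems of Phillips and Sobczyk give $\operatorname{id}(c_0)\ge1$. Amir [1] showed that $\ell_\infty/c_0$ is not injective, so $\operatorname{id}(c_0)\ge2$. Recently Lambie-Hanson and Schrittesser [13] proved $\operatorname{id}(c_0)\ge3$ under CH. They describe the computation of $\operatorname{id}(c_0)$ as a fundamental open problem of the theory, and ask whether $\operatorname{id}(c_0)=\infty$ is provable in ZFC [13, §4].

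### New results

**Theorem A (ZFC).** *Let $2^\kappa>\mathfrak c$, for example $\kappa=\mathfrak c$ or $\kappa=\operatorname{cf}\mathfrak c$. Then $\operatorname{Ext}^n(c_0(\kappa),c_0)\ne0$ for every $n\ge1$. In particular, $\operatorname{id}(c_0)=\infty$.*

Consequently $\ell_\infty/c_0$, and every space with a complemented copy of $c_0$, has infinite injective dimension.

Clausen and Scholze asked whether $\mathbb Z[S]\otimes\mathbb Z[T]=\mathbb Z[S\times T]$ has finite projective dimension in condensed abelian groups when $S,T$ are extremally disconnected; see [5], [10, Appendix to Lecture III] and [13]. They observed that $\operatorname{id}(c_0)=\infty$ would give a negative answer.

**Corollary B (ZFC).** *If $S,T$ are infinite compact spaces, then $\mathbb Z[S\times T]$ has infinite projective dimension.*

The next theorem carries the results of [8] and [4] to all degrees.

**Theorem C.** *Let $n\ge2$ and let $K$ be compact.*

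1. *(ZFC) If $K$ contains $A(\kappa)$ with $2^\kappa>\mathfrak c$, then $\operatorname{Ext}^n(C(K),c_0)\neq0$. This applies to every $K$ of finite height and weight at least $\operatorname{cf}\mathfrak c$.*
2. *(CH) $\operatorname{Ext}^n(C(K),c_0)\ne0$ if and only if $K$ is nonmetrizable.*
3. *($\mathrm{MA}(\kappa)$) $\operatorname{Ext}^n(X,c_0)=0$ for every Banach space $X$ of density at most $\kappa$.*

Thus, for each $n\geq2$, the vanishing of $\operatorname{Ext}^n(c_0(\aleph_1),c_0)$ is independent of ZFC. Our method also settles the separable case, where $n=1$ is due to [7].

**Theorem D (ZFC).** *Let $K,S$ be infinite metrizable compacta and let $n\ge1$. Then $\operatorname{Ext}^n(C(K),C(S))=0$ if and only if $S$ has finite height.*

In particular, $c_0$ has infinite projective dimension. The case $n=2$ shows that $\ell_\infty/C[0,1]$ is not separably injective.

### Method

The obstruction is finite and quantitative. In §3 we construct cocycles of every degree on finite trees, all of whose primitives have large norm. In §4 we turn these into trees of functionals with no small coherent Hahn–Banach extensions. In §§5–6 we place such trees in a compact space along nested boundary points, a device that goes back to Amir [1]. For Theorem A, set theory enters only through one counting argument, of the kind used in [8].

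## 2. A functorial resolution

We use the standard long exact sequences for $\operatorname{Ext}$; see [6]. Since $\ell_\infty$ is injective and $\ell_\infty/c_0=C(\omega^*)$,
$$\operatorname{Ext}^{n+1}(X,c_0)\cong\operatorname{Ext}^n(X,C(\omega^*))\qquad(n\ge1).\tag{1}$$

Let $E$ be a normed space with closed unit ball $B_E$. Let $PE$ be the vector space with basis $\{[e]:e\in B_E\}$, equipped with the $\ell_1$-norm. Define $q:PE\to E$ by $q[e]=e$, and put $\Omega E=\ker q$. Then $PE/\Omega E=E$ isometrically. We do not complete these spaces. Write
$$P_nE=P\Omega^{n-1}E\supseteq\Omega^nE\qquad(n\ge1).$$

Completion gives an exact sequence $0\to\overline{\Omega E}\to\ell_1(B_E)\to\overline E\to0$ with projective middle term. Dimension shifting therefore gives, for every Banach space $Y$,
$$\operatorname{Ext}^n(\overline E,Y)\cong\operatorname{coker}\big(\mathcal L(P_nE,Y)\to\mathcal L(\Omega^nE,Y)\big),\tag{2}$$
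where the map is restriction.

A linear contraction $u:E\to F$ induces the contraction $Pu:[e]\mapsto[ue]$, which restricts to $\Omega u:\Omega E\to\Omega F$. So $P_n$ and $\Omega^n$ are functors, and they carry isometric inclusions to isometric inclusions.

**Lemma 1.** *For each $z\in\Omega^nE$ there is a finite set $D\subseteq E$ such that $(\Omega^nu)z=(\Omega^nv)z$ whenever the contractions $u,v:E\to F$ agree on $D$.*

*Proof.* For $n=0$ take $D=\{z\}$. For $z=\sum a_i[z_i]$, take the union of the sets belonging to the finitely many $z_i\in\Omega^{n-1}E$. ∎

## 3. Cocycles with no small primitive

For a set $B$, an integer $p\ge-1$ and $f:B^{p+1}\to\mathbb R$, put
$$\delta f(x_0,\dots,x_{p+1})=\sum_i(-1)^if(x_0,\dots,\widehat{x_i},\dots,x_{p+1}).$$
Here $B^0$ consists of the empty tuple. We have $\delta\delta=0$ and the usual cone formula:
$$\text{if }p\ge0\text{ and }\delta f=0,\text{ then }f=\delta\big(f(v,\cdot)\big)\text{ for every }v\in B.\tag{3}$$

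A *laminar system* is a finite set $L$ with a finite indexed family $(B_\gamma)$ of nonempty subsets, any two of which are nested or disjoint. Repetitions are allowed. A *$p$-cochain* is a family $f=(f_\gamma)$ of functions $f_\gamma:B_\gamma^{p+1}\to\mathbb R$, with norm
$$\|f\|=\max_{\sigma\in L^{p+1}}\ \sum_{\gamma:\ \sigma\in B_\gamma^{p+1}}|f_\gamma(\sigma)|.$$
The operator $\delta$ acts on each component. For a cocycle $c$ of degree $p\ge0$, let
$$\operatorname{cost}(c)=\min\{\|b\|:\delta b=c\}.$$
This is finite by (3).

**Lemma 2.** *For each $p\ge0$ there are laminar systems with $p$-cocycles of norm at most $1$ and arbitrarily large cost.*

*Proof.* For $p=0$, let the $B_\gamma$ be the singletons of $L$ and let $c_\gamma=1$. Then $\|c\|=1$ and $\operatorname{cost}(c)=|L|$.

Now let $c$ be a $p$-cocycle on $(L,(B_\gamma))$. It suffices to construct a $(p+1)$-cocycle $c'$ on another system with
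$$\|c'\|\le(p+2)\|c\|,\qquad \operatorname{cost}(c)\le2\operatorname{cost}(c').$$
The construction uses first differences, as in the Erdős–Hajnal stepping-up lemma.

*Construction.* Identify $L$ with $\{1,\dots,N\}$ so that each $B_\gamma$ is an interval $[l(\gamma),r(\gamma)]$. This is possible because the family is laminar. Put $M=N^{p+2}$ and $L'=\{0,1,\dots,M\}^N$. For each $\gamma$ and each $u\in\{0,\dots,M\}^{r(\gamma)}$, let
$$B'_{\gamma,u}=\{x\in L':x_j=u_j\text{ for all }j<l(\gamma)\}.$$
These sets form a laminar system.

For $x\in B'_{\gamma,u}$, let $\Delta_u(x)\in B_\gamma\cup\{\infty\}$ be the least $j\le r(\gamma)$ with $x_j\ne u_j$, or $\infty$ if there is none. Extend $c_\gamma$ to a function $\tilde c_\gamma$ on $(B_\gamma\cup\{\infty\})^{p+1}$ that is zero on tuples containing $\infty$. Define
$$c'_{\gamma,u}(x^0,\dots,x^{p+1})=(\delta\tilde c_\gamma)\big(\Delta_u(x^0),\dots,\Delta_u(x^{p+1})\big).\tag{4}$$
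Each component is the pullback of a coboundary, so $c'$ is a cocycle.

*The norm.* Since $\delta c_\gamma=0$, the expression (4) vanishes unless exactly one of its arguments, say $\Delta_u(x^i)$, equals $\infty$. In that case $u=x^i|r(\gamma)$ and (4) equals $\pm c_\gamma(\sigma_i)$. Here $\sigma_i$ lists, for $k\ne i$, the first position at which $x^k$ differs from $x^i$. The tuple $\sigma_i$ does not depend on $\gamma$, and $u$ is determined by $i$ and $\gamma$. Summing over $\gamma$ and then over $i$ gives $\|c'\|\le(p+2)\|c\|$.

*The cost.* Let $\delta b'=c'$ and $\|b'\|=\lambda$. We choose $x\in\{1,\dots,M\}^N$ one coordinate at a time. Write
$$y^j=(x_1,\dots,x_{j-1},0,\dots,0)\quad(1\le j\le N),\qquad y^\infty=x,$$
and put $y^\sigma=(y^{j_0},y^{j_1},\dots)$ for a tuple $\sigma=(j_0,j_1,\dots)$.

Suppose $x_1,\dots,x_{k-1}$ have been chosen. Then $y^1,\dots,y^k$ are determined. For $1\le m\le M$ put $u_m=(x_1,\dots,x_{k-1},m)$ and
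$$\varepsilon(m)=\sum_{\gamma:\,r(\gamma)=k}\ \sum_{\sigma\in B_\gamma^{p+1}}|b'_{\gamma,u_m}(y^\sigma)|.$$
This makes sense because $y^j\in B'_{\gamma,u_m}$ for $j\in B_\gamma$. For fixed $\sigma$, the tuple $y^\sigma$ does not depend on $m$ or $\gamma$, and the indices $(\gamma,u_m)$ are distinct. Hence $\sum_m\varepsilon(m)\le N^{p+1}\lambda$. Choose $x_k=m$ with $\varepsilon(m)\le\lambda/N$.

Once $x$ is chosen, define
$$e_\gamma(\sigma)=b'_{\gamma,\,x|r(\gamma)}(y^\sigma)\qquad\big(\sigma\in(B_\gamma\cup\{\infty\})^{p+1}\big).$$
Our choices give
$$\sum_\gamma\sum_{\sigma\in B_\gamma^{p+1}}|e_\gamma(\sigma)|\le\lambda.\tag{5}$$

No coordinate of $x$ is zero, so $\Delta_{x|r(\gamma)}(y^j)=j$ for all $j\in B_\gamma\cup\{\infty\}$. Therefore $\delta e_\gamma=\delta\tilde c_\gamma$. Thus $\tilde c_\gamma-e_\gamma$ is a cocycle on $B_\gamma\cup\{\infty\}$, and $e_\gamma$ restricts to a cocycle on $B_\gamma$. Apply (3) to the first with $v=\infty$ and to the second with $v=l(\gamma)$. Adding the results gives $c=\delta b$, where
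$$b_\gamma(\tau)=e_\gamma(l(\gamma),\tau)-e_\gamma(\infty,\tau)\qquad(\tau\in B_\gamma^p).$$

Fix $\tau$ and sum absolute values over the $\gamma$ with $\tau\in B_\gamma^p$. The first terms contribute at most $\lambda$, by (5). The second terms are values of distinct components of $b'$ at the single tuple $(x,y^\tau)$, so they also contribute at most $\lambda$. Hence $\|b\|\le2\lambda$. ∎

The *binary system of depth $d$* is the set $2^d$ of binary words of length $d$, with the cylinders $[v]=\{w\in 2^d:w\text{ extends }v\}$ for $1\le|v|\le d$.

**Lemma 3.** *For $p\geq 1$, Lemma 2 holds with binary systems.*

*Proof.* Let $c$ be a cocycle on a laminar system. Add all singletons of $L$ to the family, with zero components. List the family as $B_1,\dots,B_d$ in order of nonincreasing size. The map
$$s:L\to2^d,\qquad s(x)=(1_{B_1}(x),\dots,1_{B_d}(x))$$
is injective. By laminarity, $v_j=s(x)|j$ is the same for all $x\in B_j$, and $B_j=s^{-1}([v_j])$.

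For $w\in2^d$, choose $\rho(w)\in L$ so that $s(\rho(w))$ shares the longest possible initial segment with $w$. Then $\rho s=\mathrm{id}$ and $\rho([v_j])\subseteq B_j$.

Put the cocycle $c_j\circ\rho$ on $[v_j]$, and put zero on all other cylinders. The resulting cocycle has norm at most $\|c\|$. Any primitive of it pulls back along $s$ to a primitive of $c$ of no larger norm. ∎

## 4. Coherent extensions of functionals

Let $\mathbf F=(F_0\subseteq F_1\subseteq\cdots)$ be a chain of normed spaces with isometric inclusions. A family of functionals $\varphi_v\in F_{|v|}^*$, indexed by $v\in2^{\le d}$, is *coherent* if $\varphi_w$ extends $\varphi_v$ whenever $w$ extends $v$.

From now on, $E_j=\ell_\infty^j$ is the span of the first $j$ unit vectors of $c_0$, and $\mathbf E=(E_j)_{j\geq0}$.

**Proposition 4.** *For every $n\ge1$ and $\lambda>0$ there are $d$ and a coherent family $\varphi_v\in(\Omega^nE_{|v|})^*$, $v\in2^{\le d}$, with $\|\varphi_v\|\le1$, that has no coherent family of extensions $\psi_v\in(P_nE_{|v|})^*$ with all $\|\psi_v\|\le\lambda$.*

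*Proof.* For a nonempty tuple $\sigma$ of words in $2^d$, let $m(\sigma)\le d$ be the length of their longest common initial segment. For a chain $\mathbf F$ and $p\ge0$, let $C^p(\mathbf F)$ be the space of families
$$f(\sigma)\in F_{m(\sigma)}^*\qquad\big(d\ge1,\ \sigma\in(2^d)^{p+1}\big)$$
that are bounded uniformly in $d$ and $\sigma$. Define $\delta f(\sigma)$ by the alternating sum of §3, restricting each term to $F_{m(\sigma)}$. Let $H^p(\mathbf F)$ be the cohomology of this complex. An element of $H^0(\mathbf F)$ is a uniformly bounded sequence of coherent families, one for each depth $d$.

*Step 1: $H^n(\mathbf E)\ne0$.* We have $E_m^*=\ell_1^m$. Assign the $j$-th coordinate of $f(\sigma)$ to the cylinder of length $j$ containing $\sigma$. This identifies the depth-$d$ part of $C^p(\mathbf E)$ with the $p$-cochains of the binary system, isometrically and compatibly with $\delta$. For each $d$, choose an $n$-cocycle of maximal cost among those of norm at most $1$. By Lemma 3, the resulting cocycle in $C^n(\mathbf E)$ has no bounded primitive.

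*Step 2: $H^p(P\mathbf F)=0$ for every chain $\mathbf F$ and $p\ge1$.* Let $\tau$ be a nonempty tuple in $2^d$ and let $e\in B_{F_{m(\tau)}}$. Let $j$ be least with $e\in F_j$. Let $w(\tau,e)\in2^d$ consist of the first $j$ common digits of $\tau$, followed by zeros. For a cochain $f$ of positive degree, define
$$(hf)(\tau)\big([e]\big)=f\big(w(\tau,e),\tau\big)\big([e]\big).$$
This is well defined because $m(w(\tau,e),\tau)\ge j$, and $\|hf\|\le\|f\|$. If $e\in B_{F_{m(\sigma)}}$, then $w(\tau,e)=w(\sigma,e)$ for every nonempty face $\tau$ of $\sigma$. The usual cone calculation therefore gives $\delta h+h\delta=\mathrm{id}$ in positive degrees.

*Step 3: dimension shifting.* The sequence of complexes
$$0\to C^\bullet(\mathbf F)\to C^\bullet(P\mathbf F)\to C^\bullet(\Omega\mathbf F)\to0$$
is exact. The first map is composition with $q$. The second is restriction, which is onto by the Hahn–Banach theorem applied to each $f(\sigma)$ separately. Step 2 and the long exact sequences give
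$$H^n(\mathbf E)\cong H^1(\Omega^{n-1}\mathbf E)\cong\operatorname{coker}\big(H^0(P_n\mathbf E)\to H^0(\Omega^n\mathbf E)\big).$$

By Step 1, some norm-one element of $H^0(\Omega^n\mathbf E)$ does not lift. Given $\lambda$, at least one of its coherent families has no coherent extension bounded by $\lambda$. ∎

## 5. A criterion for nonvanishing in all degrees

Fix an infinite cardinal $\kappa$ and $\theta\in\{\aleph_0,\aleph_1\}$. Let $T_d=\kappa^{\le d}$ be the tree of sequences in $\kappa$ of length at most $d$. "Successor" always means immediate successor. A *subtree* is a nonempty subset closed under initial segments. For a subtree $A$, let $r_A(t)$ be the longest initial segment of $t$ that lies in $A$.

Call a bounded function $f:T_d\to\mathbb R$ *simple* if $f=f\circ r_A$ for some subtree $A$ with $|A|<\theta$. This identity persists when $A$ is enlarged. So the simple functions form a linear subspace $W_d$ of $\ell_\infty(T_d)$.

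A Banach space $X$ is a **$(\kappa,\theta)$-source** if it has a dense linear subspace $X_0$ such that, for every $d\geq1$, there are $x_t\in X_0$ and $x_t^*\in B_{X^*}$, indexed by $t\in T_d\setminus\{\emptyset\}$, satisfying:

- **(S1)** For each $t$, the system $(x_{t|i},x^*_{t|i})_{1\le i\le|t|}$ is biorthogonal, and $\|\sum_ia_ix_{t|i}\|\le\max_i|a_i|$ for all scalars $a_i$.
- **(S2)** For each $x\in X_0$, the set $\{t:x_t^*(x)\ne0\}$ has size less than $\theta$.

A Banach space $Y$ is a **$(\kappa,\theta)$-target** if, for every $d\geq1$, there are a linear contraction $J:W_d\to Y$, functionals $y_t^*\in B_{Y^*}$ for $t\in T_d$, and a colouring $\chi:T_d\setminus\{\emptyset\}\to\{0,1\}$, satisfying:

- **(T1)** $y_t^*(Jf)=f(t)$ for all $t$ and $f$.
- **(T2)** If $|t|<d$ and $i\in\{0,1\}$, then $y_t^*$ is in the weak\* closure of $\{y_s^*:s\text{ is a successor of }t,\ \chi(s)=i\}$.

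**Theorem 5.** *If $X$ is a $(\kappa,\theta)$-source and $Y$ is a $(\kappa,\theta)$-target, then $\operatorname{Ext}^n(X,Y)\neq0$ for every $n\ge1$.*

*Proof.* Suppose that $\operatorname{Ext}^n(X,Y)=0$. By (2) and the open mapping theorem, there is $\lambda$ such that every contraction $\Omega^nX_0\to Y$ extends to $P_nX_0$ with norm at most $\lambda$. Take $d$ and $(\varphi_v)$ from Proposition 4, and take the source and target data for this $d$.

For $t\in T_d$, let $\bar t=(\chi(t|1),\dots,\chi(t))\in2^{|t|}$. Define contractions
$$\pi_t:X_0\to E_{|t|},\quad \pi_tx=(x^*_{t|i}(x))_i,\qquad\qquad\iota_t:E_{|t|}\to X_0,\quad\iota_ta=\sum_ia_ix_{t|i}.$$
Then $\pi_t\iota_t=\mathrm{id}$, and $\iota_s$ extends $\iota_t$ whenever $s$ extends $t$. Define a linear contraction $\Phi:\Omega^nX_0\to\ell_\infty(T_d)$ by
$$(\Phi z)(t)=\varphi_{\bar t}\big((\Omega^n\pi_t)z\big).$$

*Each $\Phi z$ is simple.* Take the finite set $D\subseteq X_0$ that Lemma 1 assigns to $z$. By (S2), there is a subtree $A$ of size less than $\theta$ outside which every $x_t^*$ vanishes on $D$. Let $t\in T_d$ and $a=r_A(t)$. Then $\pi_t$ and $\pi_a$ agree on $D$ as maps into $E_{|t|}$. Hence
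$$(\Omega^n\pi_t)z=(\Omega^n\pi_a)z\in\Omega^nE_{|a|}.$$
Since $\varphi_{\bar t}$ extends $\varphi_{\bar a}$, we get $(\Phi z)(t)=(\Phi z)(a)$, as required.

Thus $J\Phi:\Omega^nX_0\to Y$ is a contraction. Let $\Psi:P_nX_0\to Y$ extend it, with $\|\Psi\|\le\lambda$. Put
$$\xi_t=y_t^*\circ\Psi\circ P_n\iota_t\in(P_nE_{|t|})^*.$$
Then $\|\xi_t\|\le\lambda$. By (T1) and $\pi_t\iota_t=\mathrm{id}$, the functional $\xi_t$ extends $\varphi_{\bar t}$.

*Making the extensions coherent.* For $|t|<d$, use (T2) to choose an ultrafilter $\mathcal U_{t,i}$ on the successors of $t$ of colour $i$, along which $y_s^*\to y_t^*$ weak\*. For $z\in P_nE_{|t|}$ and a successor $s$ of $t$, we have $\xi_s(z)=y_s^*\big(\Psi((P_n\iota_t)z)\big)$. Therefore
$$\lim_{s\to\mathcal U_{t,i}}\xi_s(z)=\xi_t(z)\qquad(z\in P_nE_{|t|}).\tag{6}$$

For binary words $v$ with $|t|+|v|\le d$, define $\xi_{t,v}\in(P_nE_{|t|+|v|})^*$ by recursion on $|v|$:
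$$\xi_{t,\emptyset}=\xi_t,\qquad\xi_{t,\,i^\frown v}=w^*\text{-}\lim_{s\to\mathcal U_{t,i}}\xi_{s,v}.$$
By induction on $|v|$, the functional $\xi_{t,v}$ has norm at most $\lambda$ and extends $\varphi_{\bar t^\frown v}$. Moreover, $\xi_{t,v^\frown j}$ extends $\xi_{t,v}$. For $v=\emptyset$ this is (6), and the inductive step follows by taking limits.

So $\psi_v=\xi_{\emptyset,v}$ is a coherent family of extensions of $(\varphi_v)$ bounded by $\lambda$. This contradicts Proposition 4. ∎

## 6. Sources and targets

**Lemma 6.** *Let $K$ be compact.*

*(a) If $K$ contains $A(\kappa)$, then $C(K)$ is a $(\kappa,\aleph_0)$-source.*

*(b) If $K$ has a closed subspace $F$ of weight $\aleph_1$, then $C(K)$ is an $(\aleph_1,\aleph_1)$-source.*

*Proof.* In (a), let $z$ be the nonisolated point of $A(\kappa)$. In (b), choose $z\in F$ with no metrizable neighbourhood in $F$. Such a point exists because a locally metrizable compact space is metrizable. In both cases, let $X_0$ be the dense subspace of functions that are constant near $z$.

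Fix $d$. We construct the data recursively, together with open neighbourhoods $U_t$ of $z$, starting from $U_\emptyset=K$. Let $s$ be a successor of $t$. Choose distinct points $p_s,q_s\in U_t\setminus\{z\}$ as specified below. Choose a norm-one $x_s\in C(K)$ such that:

- $x_s(p_s)=1$ and $x_s(q_s)=-1$;
- $x_s$ vanishes off $U_t$;
- $x_s$ vanishes on some open neighbourhood $U_s\subseteq U_t$ of $z$.

Put $x_s^*(x)=\frac12(x(p_s)-x(q_s))$. Along each branch the sets $\{x_s\ne0\}$ are pairwise disjoint, which gives (S1).

In (a), fix in advance pairwise disjoint infinite sets $D_s\subseteq A(\kappa)\setminus\{z\}$, one for each $s\in T_d$. Take $p_s,q_s\in D_s\cap U_t$. A function in $X_0$ is constant on a cofinite subset of $A(\kappa)$, so (S2) holds.

In (b), fix a dense set $\{f_\beta:\beta<\omega_1\}$ in $C(F)$ and an injection $\alpha:T_d\to\omega_1$. Take $p_s,q_s\in (F\cap U_t)\setminus\{z\}$ with
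$$f_\beta(p_s)=f_\beta(q_s)\quad\text{for all }\beta<\alpha(s).$$
To see that this is possible, let $H\subseteq U_t$ be a closed neighbourhood of $z$ in $F$. If these countably many functions separated the points of $H\setminus\{z\}$, then with one more function they would separate the points of $H$. This would make $H$ metrizable.

For $x\in C(K)$, the restriction $x|F$ is the limit of a sequence of functions $f_\beta$. Hence $x_s^*(x)=0$ for all but countably many $s$, which is (S2). ∎

**Lemma 7.**

*(a) If $\kappa\le\mathfrak c<2^\kappa$, then $C(\omega^*)$ is a $(\kappa,\aleph_0)$-target.*

*(b) If $S$ is a metrizable compactum that does not have finite height, then $C(S)$ is an $(\aleph_0,\aleph_0)$-target.*

*(c) Under CH, $C(\omega^*)$ is an $(\aleph_1,\aleph_1)$-target.*

*Proof.* In each case $y_t^*$ will be evaluation at a point $y_t$.

(a) Every nonempty clopen subset of $\omega^*$ contains $\mathfrak c$ pairwise disjoint nonempty clopen sets. So we can choose nonempty clopen sets $V_t$, for $t\in T_d$, such that $V_\emptyset=\omega^*$ and the sets $V_{t^\frown\alpha}$, $\alpha<\kappa$, are pairwise disjoint subsets of $V_t$. Let $\rho(y)$ be the longest $t$ with $y\in V_t$, and put $Jf=f\circ\rho$. For a finite subtree $A$, the fibres of $r_A\circ\rho$ are clopen. Hence $J$ is a contraction from $W_d$ into $C(\omega^*)$.

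We choose points $y_t$ with $\rho(y_t)=t$, starting from the leaves. If $|t|=d$, take any $y_t\in V_t$. Suppose that the points $y_{t^\frown\alpha}$ have been chosen. There are $2^\kappa$ subsets of $\{y_{t^\frown\alpha}:\alpha<\kappa\}$ but only $\mathfrak c$ clopen subsets of $\omega^*$. So these points can be split into two classes that no clopen set separates. Colour the successors of $t$ accordingly.

Since $\omega^*$ is compact and zero-dimensional, the closures of the two classes meet. Let $y_t$ be a common point. It lies in $V_t$. It lies in no $V_{t^\frown\alpha}$, since each of these open sets misses one of the classes. Thus $\rho(y_t)=t$. Both (T1) and (T2) follow.

(b) Give $T_d=\omega^{\le d}$ the topology generated by the cones $\{s:s\text{ extends }t\}$ and their complements. This space is compact and metrizable, simple functions are continuous on it, and $t^\frown k\to t$ as $k\to\infty$.

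Each point of the $d$-th derivative $S^{(d)}$ is the root of a copy of $T_d$ inside any given neighbourhood. This follows by induction on $d$: take a sequence of distinct points of $S^{(d-1)}$ converging to the given point, and put copies of $T_{d-1}$ in disjoint shrinking balls around its terms.

Since $S^{(d)}\neq\emptyset$, we may therefore assume $T_d\subseteq S$. Let $J$ be the restriction to $W_d$ of a norm-one linear extension operator $C(T_d)\to C(S)$, which exists by the Borsuk–Dugundji theorem. Let $y_t=t$, and colour each node by the parity of its last entry.

(c) The subsets of $T_d=\omega_1^{\le d}$ with simple indicator functions form a Boolean algebra of size $\mathfrak c$. Let $Z$ be its Stone space, and regard $T_d$ as a dense subset of $Z$. Every simple function is a uniform limit of finitely valued simple functions, so it extends continuously to $Z$.

Let $R=\beta(\omega\times Z)\setminus(\omega\times Z)$. Under CH, the Čech–Stone remainder of any zero-dimensional, locally compact, $\sigma$-compact, noncompact space of weight at most $\mathfrak c$ is homeomorphic to $\omega^*$. This is a standard consequence of Parovičenko's theorem [15, §1.2]. So it suffices to treat $C(R)$.

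Let $Jf\in C(R)$ be induced by the function $(k,\zeta)\mapsto f(\zeta)$ on $\omega\times Z$. Fix a free ultrafilter $\mathcal U$ on $\omega$ and put $y_t=\lim_{k\to\mathcal U}(k,t)\in R$. Then (T1) holds.

Let $g\in C(R)$, and extend it continuously to $\beta(\omega\times Z)$. Each $g(k,\cdot)$ is a uniform limit of simple functions. So, given $t$ with $|t|<d$, all but countably many successors $s$ of $t$ satisfy $g(k,s)=g(k,t)$ for every $k$. These $s$ satisfy $g(y_s)=g(y_t)$. Hence (T2) holds for any colouring that splits the successors of each such $t$ into two uncountable classes. ∎

### Proof of Theorem C(1)

Replacing $\kappa$ by $\min(\kappa,\mathfrak c)$, we may assume $\kappa\le\mathfrak c<2^\kappa$. Lemmas 6(a) and 7(a), with Theorem 5, give $\operatorname{Ext}^{n-1}(C(K),C(\omega^*))\ne0$. Now apply (1).

For the second assertion, let $\kappa=\operatorname{cf}\mathfrak c$. This cardinal is regular, and $2^\kappa=\mathfrak c^\kappa>\mathfrak c$ by König's theorem. Let $K$ have finite height and weight at least $\kappa$, so that $|K|\ge\kappa$. We show that $K$ contains $A(\kappa)$.

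By compactness, there are points all of whose neighbourhoods have size at least $\kappa$. Since $K$ is scattered, one such point $z$ has a closed neighbourhood $H$ containing no other. Let $j$ be largest with $|H^{(j)}|\ge\kappa$. By regularity of $\kappa$, the set $H^{(j+1)}\setminus\{z\}$ lies in an open set $U$ of size less than $\kappa$. Then $H^{(j)}\setminus U$ has size at least $\kappa$, and $z$ is its only accumulation point. This gives a copy of $A(\kappa)$. ∎

### Proof of Theorem A

We have $c_0(\kappa)\cong C(A(\kappa))$, so Theorem C(1) covers $n\ge2$. The case $n=1$ is classical for every uncountable $\kappa$; see [8, §2]. ∎

### Proof of Theorem C(2)

A separable Banach space has a projective resolution by separable spaces. Sobczyk's theorem therefore gives
$$\operatorname{Ext}^n(X,c_0)=0\qquad(X\text{ separable},\ n\ge1).\tag{7}$$
This covers metrizable $K$.

Juhász [11] proved that under CH every nonmetrizable compact space has a closed subspace of weight $\aleph_1$. This reduction is also used in [4]. Now apply Lemmas 6(b) and 7(c), Theorem 5 and (1). ∎

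### Proof of Theorem D

If $S$ has finite height, then $C(S)\cong c_0$, and (7) applies. Otherwise, note that $K$ contains $A(\aleph_0)$, and apply Lemmas 6(a) and 7(b) and Theorem 5. ∎

## 7. Vanishing under Martin's axiom

**Proposition 8.** *Assume $\mathrm{MA}(\kappa)$, with $\kappa$ infinite. Let $Z$ be a closed subspace of a Banach space $X$ of density at most $\kappa$. Every operator $T:Z\to\ell_\infty/c_0$ extends to $X$ with norm at most $11\|T\|$.*

A space of density at most $\kappa$ has a projective resolution by spaces of density at most $\kappa$. So Proposition 8 and (1) imply **Theorem C(3)**.

The proposition also shows that $C(\omega^*)$ is consistently $\aleph_2$-injective, which was asked in [3]. Koszmider and Rojek [12] proved a related extension theorem for operators defined on $c_0(\kappa)$. Our partial order is modelled on that of [14].

*Proof.* Let $\|T\|\leq1$. Choose a linear, possibly unbounded, lifting $z\mapsto(\tau_k(z))_{k\in\omega}\in\ell_\infty$ of $T$. For every finite-dimensional $G\subseteq Z$, compactness of $B_G$ gives
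$$\limsup_k\|\tau_k|G\|\le1.\tag{8}$$

Choose vectors $(e_\alpha)_{\alpha\in I}$, with $|I|\le\kappa$, that are linearly independent modulo $Z$ and together with $Z$ span a dense subspace of $X$. Put $V_A=\operatorname{span}\{e_\alpha:\alpha\in A\}$. For $\eta\in\mathbb R^A$, let $\tau_k^\eta$ be the linear extension of $\tau_k$ to $Z+V_A$ with $\tau_k^\eta(e_\alpha)=\eta(\alpha)$.

For each finite $R\subseteq I$, use compactness to fix a finite-dimensional $G_R\subseteq Z$ such that
$$\operatorname{dist}(v,G_R)\le2\operatorname{dist}(v,Z)\qquad(v\in V_R).$$

**Claim.** *Let $A_1,A_2\subseteq I$ be finite and let $R=A_1\cap A_2$. Let $G_1,G_2\subseteq Z$ be finite-dimensional, with $G_R\subseteq G_i$ and $\|\tau_k|G_i\|\le2$. Then some $\eta\in\mathbb Q^{A_1\cup A_2}$ satisfies $\|\tau_k^\eta|(G_i+V_{A_i})\|\le11$ for $i=1,2$.*

To prove the claim, extend $\tau_k|G_R$ to $G_R+V_R$ with norm at most $2$. This defines $\eta$ on $R$. Let $x=g+v\in G_i+V_R$. Choose $g'\in G_R$ with $\|g'+v\|\le2\|x\|$. Then $\|g-g'\|\le3\|x\|$, so
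$$|\tau_k^\eta(x)|\le|\tau_k^\eta(g'+v)|+|\tau_k(g-g')|\le10\|x\|.$$
Extend by Hahn–Banach to $G_i+V_{A_i}$, separately for $i=1,2$. This defines $\eta$ on the disjoint sets $A_i\setminus R$. A small perturbation makes $\eta$ rational and proves the claim.

A *condition* is a tuple $p=(A,G,m,(\eta_k)_{k<m})$ such that:

- $A\subseteq I$ is finite, $m\in\omega$, and $\eta_k\in\mathbb Q^A$ for $k<m$;
- $G\subseteq Z$ is finite-dimensional and contains $G_R$ for every $R\subseteq A$;
- $\|\tau_k|G\|\le2$ for all $k\ge m$.

A condition $p'=(A',G',m',(\eta'_k))$ *extends* $p$ if $A'\supseteq A$, $G'\supseteq G$, $m'\ge m$, $\eta_k'|A=\eta_k$ for $k<m$, and
$$\|\tau_k^{\eta'_k}|(G+V_A)\|\le11\qquad(m\le k<m').$$
This relation is transitive.

Suppose that two conditions have the same $m$, and that their functions $\eta_k$ agree on the common domain. Then they have a common extension. Indeed, take $A'$ and then $G'$ large enough, and choose $m'\ge m$ by (8). For $k<m$, take the union of the two given functions. For $m\le k<m'$, use the claim. Assign the value zero at any remaining coordinates.

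The $\Delta$-system lemma now shows that the partial order is ccc. Applying the same construction to two equal conditions shows that each of the requirements $\alpha\in A$, $z\in G$ and $m\ge j$ defines a dense set.

Fix a dense set $D\subseteq Z$ with $|D|\le\kappa$. By $\mathrm{MA}(\kappa)$, some filter meets these dense sets for all $\alpha\in I$, $z\in D$ and $j\in\omega$. It determines functions $\eta_k\in\mathbb Q^I$ for all $k$.

Each $x\in\operatorname{span}D+V_I$ lies in $G+V_A$ for some condition in the filter. Hence $|\tau_k^{\eta_k}(x)|\le11\|x\|$ for all large $k$. The map $x\mapsto(\tau_k^{\eta_k}(x))_k+c_0$ therefore has norm at most $11$, and it agrees with $T$ on $D$. Extend it to $X$ by continuity. ∎

## 8. Proof of Corollary B

The reduction is due to Clausen and Scholze, as reported in [13]. We include the argument for completeness.

Let $K$ be compact, and suppose that $\mathbb Z[K]$ has projective dimension at most $n$, where $n\ge1$. Choose a hypercover $K_\bullet\to K$ by extremally disconnected compacta. Then $\mathbb Z[K_\bullet]$ is a projective resolution of $\mathbb Z[K]$. By [16, Theorem 3.3], the complex
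$$0\to C(K)\to C(K_0)\xrightarrow{\delta}C(K_1)\xrightarrow{\delta}\cdots$$
is exact. Each $C(K_j)$ is an injective Banach space [2, §1.3].

By the assumption on $\mathbb Z[K]$, the cokernel of $\partial:\mathbb Z[K_{n+1}]\to\mathbb Z[K_n]$ is projective. So the image of $\partial$ is a projective direct summand, and there is $h:\mathbb Z[K_n]\to\mathbb Z[K_{n+1}]$ with $\partial h\partial=\partial$.

Since $K_n$ is extremally disconnected, $h$ is given on each piece of a finite clopen partition by a finite integer combination of continuous maps into $K_{n+1}$. It therefore induces a bounded operator $h^*:C(K_{n+1})\to C(K_n)$ with $\delta h^*\delta=\delta$. Then $\mathrm{id}-h^*\delta$ projects $C(K_n)$ onto $\ker\delta$. Hence $\ker\delta$ is injective, and $\operatorname{id}(C(K))\le n$.

If $S$ and $T$ are infinite, then $C(S\times T)$ contains a complemented copy of $c_0$ [9]. By Theorem A, it has infinite injective dimension. So $\mathbb Z[S\times T]$ has infinite projective dimension. ∎
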